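\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\def\bZ{\mathbb{Z}}
\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\bL{\mathbb{L}}
\def\bT{\mathbb{T}}
\def\bi{\mathbf{i}}
\def\cO{\mathcal{O}}
\def\cH{\mathcal{H}}
\def\cU{\mathcal{U}}
\def\cS{\mathcal{S}}
\def\fh{\mathfrak{h}}
\DeclareMathOperator{\mir}{mir}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nb}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}

\numberwithin{equation}{section}

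\begin{document}

\title[Integral cycles and mirror maps for toric CY]{Integral cycles and mirror maps\\ for toric Calabi-Yau manifolds and orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Hosono's conjecture for semi-projective toric Calabi-Yau orbifolds of every dimension. The compactly supported $K$-group is isomorphic to the integral middle homology of the mirror, by an isomorphism which takes central charges to periods and the Euler form to the intersection form, up to a universal sign. As a consequence we obtain the conjecture of Chan, Lau and Leung in its integral form: for every semi-projective toric Calabi-Yau manifold, the map defined by genus 0 open Gromov-Witten invariants is inverse to a mirror map given by periods over part of an integral basis of cycles.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a toric Calabi-Yau manifold of dimension $n\geq2$. Its fan $\Sigma$ lies in $N_\bR$, where $N=\bZ^n$, and has ray generators
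$$v_i=(w_i,1),\quad i\in I:=\{0,\ldots,m-1\}.$$
We always take $X$ to be \emph{semi-projective}. This means that the support of $\Sigma$ is the cone over an $(n-1)$-dimensional lattice polytope $\Delta$, and that $\Sigma$ carries a strictly convex piecewise linear function. Write $D_i$ for the toric divisors and put $l=m-n$. Fix a basis $\gamma_1,\ldots,\gamma_l$ of $H_2(X;\bZ)$ dual to a nef basis, and put $Q^a_i=D_i\cdot\gamma_a$.

The mirror of $X$ is the family
\begin{equation}\label{eq:mirror}
\check X_A=\left\{(u,v,z)\in\bC^2\times(\bC^\times)^{n-1}\mid uv=f_A(z)\right\},\quad f_A(z)=\sum_iA_iz^{w_i},
\end{equation}
with the holomorphic volume form
$$\Omega=\frac{dz_1}{z_1}\wedge\cdots\wedge\frac{dz_{n-1}}{z_{n-1}}\wedge\frac{du}{u}.$$
Up to isomorphism the pair $(\check X_A,\Omega)$ depends only on the parameters $y_a=\prod_iA_i^{Q^a_i}$, and we also write $\check X_y$. The normalized volume form is $\check\Omega=(2\pi\bi)^{1-n}\Omega$, where $\bi=\sqrt{-1}$.

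Chan, Lau and Leung \cite{CLL12} obtained this family by an SYZ construction. Their coefficients involve the series
$$1+\delta_i(q)=\sum_{\alpha}n_{\beta_i+\alpha}q^\alpha$$
in the complexified K\"ahler parameters $q=(q_1,\ldots,q_l)$. Here $\beta_i$ is the class of the basic disk meeting $D_i$, the sum is over effective curve classes, and $n_{\beta_i+\alpha}$ is the genus 0 open Gromov-Witten invariant of a moment map fiber \cite{FOOO10}.

\begin{defn}\label{defn:SYZ}
The \emph{SYZ map} $q\mapsto y=\phi(q)$ is given by
$$y_a=q_a\prod_{i\in I}(1+\delta_i(q))^{Q^a_i},\quad a=1,\ldots,l.$$
\end{defn}

\begin{conj}[Conjecture 1.1 in \cite{CLL12}, as corrected in \cite{CLT13}]\label{conj:CLL}
For $q$ near $0$, some classes $\Gamma_1,\ldots,\Gamma_l$ which extend to a basis of $H_n(\check X_{\phi(q)};\bZ)$ satisfy
\begin{equation}\label{eq:CLL}
q_a=\exp\left(-\int_{\Gamma_a}\check\Omega\right),\quad a=1,\ldots,l.
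\end{equation}
\end{conj}

\begin{nb}
The need to normalize the volume form is noted in \cite[Section 5.2]{CLT13}. We will see in Remark~\ref{nb:normalization} that the factor $(2\pi\bi)^{1-n}$ is the only possible one, up to sign.
\end{nb}

The conjecture was proved for surfaces in \cite{LLW12}. Chan, Lau and Tseng \cite[Theorem 5]{CLT13} proved \eqref{eq:CLL} for the canonical bundle $K_Y$ of a toric Fano manifold, but with cycles having complex coefficients. Chan, Cho, Lau and Tseng \cite[Corollary 1.7]{CCLT16} extended this to all $X$, again over $\bC$. Integral cycles with the required logarithmic periods were constructed by Doran and Kerr \cite{DK11} when $Y$ is a del Pezzo surface. The tropical cycles of Ruddat and Siebert \cite{RS20}, together with Lau's comparison of slab functions and open invariants \cite{L15}, give a route to such cycles in general; see also \cite{W20}.

Conjecture~\ref{conj:CLL} concerns a small part of the lattice $H_n(\check X_A;\bZ)$, whose rank is the normalized volume $\Vol(\Delta)$. The whole lattice is the subject of a conjecture of Hosono \cite[Conjectures 2.2 and 6.3]{H06}. Let $K^c(X)$ be the Grothendieck group of coherent sheaves supported on the union of the compact toric strata, with Euler form $\chi(E,E')=\chi(E^\vee\otimes E')$. Define the Gamma series $\Phi(A)\in K(X)\otimes\bC$ by
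\begin{equation}\label{eq:Gamma_manifold}
\ch\Phi(A)=\sum_{d\in H_2(X;\bZ)}\ \prod_{i\in I}\frac{A_i^{d_i+D_i/2\pi\bi}}{\Gamma(1+d_i+D_i/2\pi\bi)},\quad d_i=D_i\cdot d.
\end{equation}
The \emph{central charge} of $E\in K^c(X)$ is
$$\chi(E\otimes\Phi(A))=\int_X\ch(E)\ch(\Phi(A))\Td(X).$$
Hosono's conjecture, which he formulated in the local case for resolutions of abelian quotient singularities in dimension 3, predicts an isomorphism of $K^c(X)$ with $H_n(\check X_A;\bZ)$ matching central charges with periods and the two bilinear forms with each other. The statement also makes sense for toric Calabi-Yau orbifolds. In that case the sum in \eqref{eq:mirror} runs over all lattice points of $\Delta$, and $\Phi$ is the $K$-theory valued Gamma series of Borisov and Horja \cite{BH06}, recalled in Subsection~\ref{subsec:Gamma}.

Fang, Liu, Yu and Zong \cite{FLYZ25} recently proved the isomorphism and the period formula for $n=3$, including orbifolds, by reduction to the mirror curve. In higher dimensions, Iritani \cite{I23} treated the structure sheaf of the zero section of $K_Y$. Yamamoto \cite{Y26} computed leading asymptotics of periods, and intersection numbers, for cycles attached to compact toric divisors in the smooth case. Han \cite{Han24} studied a dual problem in all dimensions, in which $K(X)$ is matched with noncompact cycles. To our knowledge, the lattice of compact cycles has not been identified for general $X$ of dimension $n\geq4$.

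In this paper we prove Hosono's conjecture in all dimensions. Below, $\cU$ is an explicit region near the large complex structure limit, on which logarithms of the $A_i$, $i\in I$, have been chosen; see Subsection~\ref{subsec:region}.

\begin{thm}\label{thm:main}
Let $X$ be a semi-projective toric Calabi-Yau orbifold of dimension $n\geq2$. There is an isomorphism
$$\mir:K^c(X)\overset{\cong}{\longrightarrow}H_n(\check X_A;\bZ),$$
flat in $A\in\cU$, with the following properties for all $E,E'\in K^c(X)$.
\begin{enumerate}
\item $\int_{\mir(E)}\Omega=(2\pi\bi)^n\,\chi(E\otimes\Phi(A))$.
\item $\mir(E)\cdot\mir(E')=(-1)^{n(n+1)/2}\,\chi(E,E')$.
\item The monodromy $\log A_i\mapsto\log A_i+2\pi\bi$ takes $\mir(E)$ to $\mir(E\otimes\cO(D_i))$.
\end{enumerate}
If $X$ is a manifold, then $\mir$ is determined by \textup{(1)}.
\end{thm}

In particular, analytic continuation of the central charges along any loop of $\Delta$-regular polynomials is induced by an automorphism of the lattice $K^c(X)$ preserving $\chi$, as Hosono predicted. Combining Theorem~\ref{thm:main} with the computation of open invariants in \cite{CCLT16} gives the following.

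\begin{thm}\label{thm:CLL}
Conjecture~\ref{conj:CLL} holds for every semi-projective toric Calabi-Yau manifold. More precisely, for $q$ near $0$ and a choice of the $\log q_a$, there are flat classes $\Gamma_0,\Gamma_1,\ldots,\Gamma_l$ which extend to a basis of $H_n(\check X_{\phi(q)};\bZ)$ and satisfy
$$\int_{\Gamma_0}\check\Omega=2\pi\bi,\qquad\int_{\Gamma_a}\check\Omega=-\log q_a\quad(a=1,\ldots,l).$$
Any flat class with complex coefficients which satisfies the $a$-th equation of \eqref{eq:CLL} lies in $\Gamma_a+\bZ\Gamma_0$.
\end{thm}

So the cycles of \cite{CLT13,CCLT16}, rescaled to match $\check\Omega$, are in fact integral.

The proof of Theorem~\ref{thm:main} runs as follows. We replace $\check X_A$ by the Landau-Ginzburg model $z_nf_A(z)$ on $(\bC^\times)^n$ and pass to the universal cover, which is mirror to working equivariantly on $X$. Each torus fixed point of $X$ then has an explicit mirror cycle, a product of Hankel contours. Evaluating a cohomology class on these cycles gives a Laurent polynomial for each maximal cone of $\Sigma$.

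The main observation is that these Laurent polynomials agree on common faces, so that they define an \emph{integral} class in the equivariant $K$-group of $X$. The resulting map is onto, because the positive real locus goes to $[\cO_X]$ and monodromy supplies all line bundles. It is injective by a rank count. This identifies the lattices without any decomposition of the mirror. Periods and intersection numbers are then computed on the Hankel cycles alone, by localization.

Several ingredients come from earlier work. Cycles of Hankel type attached to a regular triangulation, with their periods and intersection numbers for generic exponents, were studied by Matsubara-Heo \cite{MH19} and by Goto and Matsubara-Heo \cite{GMH20}. The use of the positive real locus and its monodromy is due to Iritani \cite{I09}, in his identification of integral structures for compact weak Fano toric orbifolds. The description of equivariant $K$-theory by piecewise Laurent polynomials is due to Vezzosi and Vistoli \cite{VV03} for smooth toric varieties.

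The paper has four further sections. Section~\ref{sec:K} describes the $K$-groups of $X$ in terms of fixed points. Section~\ref{sec:cycles} constructs $\mir$ and proves parts (2) and (3) of Theorem~\ref{thm:main}. Section~\ref{sec:periods} computes the periods and completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:CLL}. Section~\ref{sec:discussions} discusses the relation with closed Gromov-Witten invariants and some questions left open.

\section{Computing $K$-groups via fixed points}\label{sec:K}

In this section we show that the equivariant $K$-group with compact support is dual, over the integers, to a ring of piecewise Laurent polynomials. The arguments are standard (cf.\ \cite{VV03,BH15}). We include them because integrality is essential for us.

\subsection{Toric Calabi-Yau orbifolds}

From now on $\Sigma$ is only required to be simplicial, and the other assumptions of the introduction remain in force. We identify cones with subsets of $I$. The letter $\sigma$ always denotes a maximal cone. Let $M=\Hom(N,\bZ)$, and regard $M$ as a sublattice of $\bZ^I$, and of each $\bZ^\sigma$, through $b\mapsto(\langle v_i,b\rangle)_i$.

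Put $T=N\otimes\bC^\times$ and $G=\ker((\bC^\times)^I\to T)$. The orbifold is the quotient stack \cite{BCS05}
$$X=[U/G],\quad U=\{x\in\bC^I\mid\{i:x_i=0\}\in\Sigma\}.$$
For $\tau\in\Sigma$ let $V(\tau)\subset X$ be given by $x_i=0$ for $i\in\tau$, and let $O_\tau$ be its open orbit. The fixed point $p_\sigma=V(\sigma)$ has a stabilizer $G_\sigma$ with character group $\bZ^\sigma/M$, and $\sum_\sigma|G_\sigma|=\Vol(\Delta)$. The \emph{core} of $X$ is the union of the compact $V(\tau)$. These correspond to the \emph{interior} cones, those not contained in the boundary of $|\Sigma|$.

Let $K$ and $K^c$ be the Grothendieck groups of coherent sheaves on $X$ and of those supported on the core. Let $K_T$ and $K^c_T$ be their $T$-equivariant versions, formed from $(\bC^\times)^I$-equivariant sheaves on $U$. With $L_i=\cO(D_i)$, all four are modules over
$$P=\bZ[L_i^{\pm1}:i\in I].$$
The subring $\Lambda=\bZ[M]\subset P$, spanned by the monomials $L^b$ with $b\in M$, is the representation ring of $T$. The equivariant Euler characteristic is a $\Lambda$-linear map $\chi_T:K^c_T\to\Lambda$.

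For $\tau\in\Sigma$ put $P_\tau=\bZ[L_i^{\pm1}:i\in\tau]$, and write $F\mapsto F|_\tau$ for the substitution $L_j=1$, $j\notin\tau$. Then $P_\sigma$ is the equivariant $K$-group of $p_\sigma$, and it is free of rank $|G_\sigma|$ over $\Lambda$. Let $\tr_\sigma:P_\sigma\to\Lambda$ be the projection which deletes the monomials $L^k$ with $k\in\bZ^\sigma\setminus M$. We have
\begin{equation}\label{eq:chi_point}
\chi_T(\cO_{p_\sigma}\otimes F)=\tr_\sigma(F|_\sigma),\quad F\in P.
\end{equation}

\subsection{Duality and localization}

\begin{lem}\label{lem:duality}
The $\Lambda$-modules $K_T$ and $K^c_T$ are free of rank $\Vol(\Delta)$, the pairing $\chi_T(E\otimes F)$ between them is perfect, and $P\to K_T$ is surjective. Moreover $K=K_T\otimes_\Lambda\bZ$ and $K^c=K^c_T\otimes_\Lambda\bZ$, so that $K^c=\Hom(K,\bZ)$.
\end{lem}

\begin{proof}
Let $h=\max_\sigma h_\sigma$ be a strictly convex piecewise linear function, with $h_\sigma$ linear and equal to $h$ on $\sigma$. Choose a generic vector $\nu$ in the interior of $|\Sigma|$, and order the maximal cones by the distinct numbers $h_\sigma(\nu)$. Expand $\nu$ in the basis $(v_i)_{i\in\sigma}$, and let $\sigma^+$ and $\sigma^-$ be the sets of indices with positive and negative coefficients. The function $h_\sigma-h_{\sigma'}$ vanishes on $v_i$ for $i\in\sigma\cap\sigma'$ and is positive on $v_i$ for $i\in\sigma\setminus\sigma'$. Evaluating it at $\nu$ gives
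\begin{equation}\label{eq:order}
\sigma^+\subset\sigma'\ \Rightarrow\ \sigma\leq\sigma',\qquad\sigma^-\subset\sigma'\ \Rightarrow\ \sigma'\leq\sigma.
\end{equation}

Let $p$ be a point in the relative interior of a cone $\tau$. Then $\sigma^\pm\subset\tau\subset\sigma$ if and only if $p\mp t\nu$ is in the interior of $\sigma$ for small $t>0$. Since $|\Sigma|$ is convex, $p+t\nu$ always lies in $|\Sigma|$, while $p-t\nu$ does so exactly when $\tau$ is interior. Hence the cells
$$X^\pm_\sigma=\bigcup_{\sigma^\pm\subset\tau\subset\sigma}O_\tau\cong[\bC^{\sigma^\mp}/G_\sigma]$$
partition the core (sign $+$) and $X$ (sign $-$). The closure of $X_\sigma^\pm$ is $V(\sigma^\pm)$, so by \eqref{eq:order} these partitions come from filtrations by closed substacks.

Let $k$ run over representatives of $\bZ^\sigma/M$. By d\'evissage, the localization sequence and homotopy invariance \cite{T87}, the classes
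$$E_{\sigma,k}=\cO_{V(\sigma^+)}\otimes L^k,\qquad F_{\sigma,k}=\cO_{V(\sigma^-)}\otimes L^{-k}=L^{-k}\prod_{i\in\sigma^-}(1-L_i^{-1})$$
generate $K^c_T$ and $K_T$ over $\Lambda$. In the same way they generate $K^c$ and $K$ over $\bZ$.

If $V(\sigma^+)$ meets $V(\sigma'^-)$, then $\sigma^+\cup\sigma'^-$ lies in a maximal cone $\sigma''$, and \eqref{eq:order} gives $\sigma\leq\sigma''\leq\sigma'$. For $\sigma=\sigma'$ the two substacks meet transversally in $p_\sigma$, so $\chi_T(E_{\sigma,k}\otimes F_{\sigma,k'})=\delta_{kk'}$ by \eqref{eq:chi_point}. The matrix of the pairing is therefore unitriangular, both equivariantly and non-equivariantly. Both generating sets are thus bases, and all the assertions follow.
\end{proof}

Let $R$ be the ring of tuples $(F_\sigma)\in\bigoplus_\sigma P_\sigma$ such that $F_\sigma|_{\sigma\cap\sigma'}=F_{\sigma'}|_{\sigma\cap\sigma'}$ for all $\sigma$ and $\sigma'$.

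\begin{prop}\label{prop:R}
\begin{enumerate}
\item The restriction map $P\to R$ is surjective, and $R$ has rank $\Vol(\Delta)$ over $\Lambda$.
\item Restriction to the fixed points gives $K_T\cong R$, so that $K^c_T\cong\Hom_\Lambda(R,\Lambda)$.
\item For each $E\in K^c_T$ there are $0\neq g\in\Lambda$ and $F_\sigma\in P_\sigma$ with $gE=\sum_\sigma F_\sigma\cO_{p_\sigma}$.
\end{enumerate}
\end{prop}

\begin{proof}
As an abelian group, $P=\bigoplus_{S\subset I}P^\circ_S$, where $P^\circ_S=\bigotimes_{i\in S}(1-L_i)\bZ[L_i^{\pm1}]$. Restriction to $\tau$ is the projection onto the summands with $S\subset\tau$. An element of $R$ has a well-defined component in $P^\circ_S$ for every $S\in\Sigma$, and the sum of these components lifts it to $P$. Also $R$ contains $\bigoplus_\sigma P^\circ_\sigma$, and $P_\sigma^\circ$ is a nonzero principal ideal of $P_\sigma$. This proves (1).

By (1) and Lemma~\ref{lem:duality}, restriction maps the free module $K_T$ onto $R$, which has the same rank. This gives (2). By \eqref{eq:chi_point}, the map $\bigoplus P_\sigma\to K^c_T$ in (3) is the transpose of the inclusion $R\subset\bigoplus P_\sigma$ with respect to the perfect pairings $\tr_\sigma(FF')$. It is therefore an isomorphism over the fraction field of $\Lambda$.
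\end{proof}

\section{Integral cycles and $K$-classes}\label{sec:cycles}

In this section we identify $K^c_T$ with a homology group of the universal cover of the Landau-Ginzburg mirror. The main result is Theorem~\ref{thm:lattice}. The isomorphism $\mir$ is its non-equivariant specialization.

\subsection{The large complex structure region}\label{subsec:region}

Let $v_j=(w_j,1)$, $j\in J$, be the lattice points of $\Delta$ which are not among the $v_i$, $i\in I$. For a manifold, $J$ is empty. Put $r=|I|+|J|$ and $f_A=\sum_{i\in I\cup J}A_iz^{w_i}$. For each $\sigma$ and each $j\in I\cup J$ write $v_j=\sum_{i\in\sigma}c^\sigma_{ji}v_i$, and let $c\geq1$ be an upper bound for all the sums $\sum_i|c^\sigma_{ji}|$. Fix
$$0<\epsilon<\min\{r^{-c},(2rc)^{-r}\}.$$
We define $\cU$ to be the set of points $A=((\log A_i)_{i\in I},(A_j)_{j\in J})\in\bC^I\times\bC^J$ such that
\begin{equation}\label{eq:U}
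|A_j|<\epsilon\prod_{i\in\sigma}|A_i|^{c^\sigma_{ji}}\quad\text{for all $\sigma$ and all $j\in(I\cup J)\setminus\sigma$.}
\end{equation}
It retracts onto its convex subset $\{A_j=0,\ j\in J\}$, which contains the point $\log A_i=-th(v_i)$ for $t\gg0$. So $\cU$ is contractible. For a manifold, \eqref{eq:U} bounds finitely many nonconstant monomials in the $y_a$. Their exponents are nonnegative because the basis is nef, so $\cU$ contains all $A$ with $y$ small.

Let $s=(s_1,\ldots,s_n)$ be the coordinates on $M_\bC$, and let $z_k=e^{s_k}$ be the coordinates on $\bT=M_\bC/2\pi\bi M$. Put
$$W_i=A_ie^{\langle v_i,s\rangle},\qquad W=\sum_{i\in I\cup J}W_i=z_nf_A(z_1,\ldots,z_{n-1}).$$
For $i\in I$ we have $W_i=e^{\zeta_i}$ with $\zeta_i=\log A_i+\langle v_i,s\rangle$. The vector $\mathbf e=(0,\ldots,0,1)\in M$ satisfies $W_i(s+t\mathbf e)=e^tW_i(s)$. The inequalities \eqref{eq:U} hold equally with $W_i$ in place of $A_i$. In particular,
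\begin{equation}\label{eq:small}
1\leq|W_i|\leq r\text{ for all }i\in\sigma\quad\Rightarrow\quad|W_j|<1\text{ for all }j\notin\sigma.
\end{equation}

A Laurent polynomial is called \emph{regular} if, for every face of its Newton polytope including the polytope itself, the part supported on that face has no critical point on its zero set in the torus \cite{B93}.

\begin{lem}\label{lem:regular}
For $A\in\cU$, the Laurent polynomials $f_A$ and $1+W$ are regular.
\end{lem}

\begin{proof}
Both assertions follow if $\sum_{v_i\in F}W_iv_i$ has no zero on $\bT$ for every face $F$ of $\Delta$. Fix a point, and translate it along $\bR\mathbf e$ so that $\max_{v_i\in F}|W_i|=1$. Put $\delta=1/(2rc)$ and $S=\{i:v_i\in F,\ |W_i|\geq\delta\}$.

The vector $\sum_{j\in S}v_j$ lies in the cone over $F$. It therefore equals $\sum_{i\in\tau}c_iv_i$ with $c_i>0$, for a cone $\tau$ whose generators lie in $F$. Choose $\sigma\supset\tau$. If $S\not\subset\sigma$, then \eqref{eq:U} gives
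$$\delta^r\leq\prod_{j\in S}|W_j|<\epsilon\prod_{i\in\tau}|W_i|^{c_i}\leq\epsilon,$$
contrary to the choice of $\epsilon$. So $S\subset\sigma$. Take $i_0\in S$ with $|W_{i_0}|=1$. In the basis $(v_i)_{i\in\sigma}$, the coefficient of $v_{i_0}$ in $\sum_{v_i\in F}W_iv_i$ has absolute value at least $1-rc\delta>0$.
\end{proof}

\subsection{The Landau-Ginzburg model}

By Lemma~\ref{lem:regular}, the hypersurface $Z=f_A^{-1}(0)\subset(\bC^\times)^{n-1}$ and the variety $\check X_A$ are smooth. The formulas $u=W$ and $v=1/z_n$ identify $\bT$ with $\{v\neq0\}\subset\check X_A$. Under this identification $\Omega$ becomes $ds=ds_1\wedge\cdots\wedge ds_n$. Translation by $t\mathbf e$ extends to the action $(u,v,z)\mapsto(e^tu,e^{-t}v,z)$ of $t\in\bC$ on $\check X_A$, which preserves $\Omega$. We write $W=u$ on all of $\check X_A$.

Let $Y$ be one of $\check X_A$, $\bT$ and $M_\bC$, and put $Y^-=\{\re W<0\}\subset Y$. A compact relative cycle $\Theta$ of $(Y,Y^-)$ extends to a locally finite cycle $\widehat\Theta$, obtained by attaching the collar swept out by $\partial\Theta$ under the flow for real $t\geq0$. On this collar, $\re W$ is bounded above by a negative multiple of $e^t$. If two relative cycles are homologous, their extensions differ by the boundary of a chain with the same decay.

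\begin{lem}\label{lem:LG}
The natural maps
$$H_n(\check X_A;\bZ)\longrightarrow H_n(\check X_A,\check X_A^-;\bZ)\longleftarrow H_n(\bT,\bT^-;\bZ)$$
are isomorphisms. If a cycle $C$ on the left corresponds to $\Theta$ on the right, then
$$\int_C\Omega=\int_{\widehat\Theta}e^W\,ds.$$
\end{lem}

\begin{proof}
The set $\check X_A^-$ is the product of $(\bC^\times)^{n-1}$ and a half-plane. Its $n$-th homology vanishes, and its homology injects into that of $\check X_A$, as one sees by projecting to $(\bC^\times)^{n-1}$. So the first map is an isomorphism.

The complement of $\bT$ is the smooth divisor $D=Z\times\bC_u$, and $D\cap\check X_A^-\hookrightarrow D$ is a homotopy equivalence. By the Thom isomorphism, $H_*(\check X_A^-,\bT^-)\to H_*(\check X_A,\bT)$ is an isomorphism. This is equivalent to the statement that $H_*(\bT,\bT^-)\to H_*(\check X_A,\check X_A^-)$ is an isomorphism.

By Stokes' theorem, $\int_{\widehat\Theta}e^W\Omega=\int_Ce^u\Omega$. Moving $C$ by the flow shows that this equals $\int_C\exp(e^tu)\,\Omega$ for every real $t$. Now let $t\to-\infty$.
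\end{proof}

We need the following known facts. Fix an $n$-dimensional lattice polytope, and let $Z'\subset\bT$ be the zero set of a regular Laurent polynomial with this Newton polytope.
\begin{enumerate}
\item[(a)] The pairs $(\bT,Z')$ have the homotopy type of finite CW pairs, and they form a locally trivial family over the space of regular polynomials. This is Ehresmann's theorem on a smooth toric compactification in which the closure of $Z'$ is transverse to the boundary strata.
\item[(b)] The pair $(\bT,Z')$ is $(n-1)$-connected \cite{O91}. Given (a), this is also a case of the Lefschetz theorem in \cite[Part II, Section 1.2]{GM88}.
\item[(c)] The Euler characteristic of $Z'$ is $(-1)^{n-1}$ times the normalized volume of the polytope \cite{K76}.
\end{enumerate}
We apply them to $Z'=\{1+W=0\}$. The Newton polytope is the pyramid of height one over $\Delta$, and has normalized volume $\Vol(\Delta)$. The flow identifies $\bT^-$ with the product of $Z'$ and a half-plane. So by (a), the groups $H_n(M_\bC,M_\bC^-;\bZ)$ form a local system on $\cU$. Parallel transport is given by regarding a relative cycle for $A$ as a relative cycle for nearby parameters. Let
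$$\cH=H_n(M_\bC,M_\bC^-;\bZ)$$
be the group of flat sections.

For $k\in\bZ^I$, let $A^{(k)}\in\cU$ be obtained from $A$ by adding $2\pi\bi k_i$ to each $\log A_i$. This does not change $W$. We make $\cH$ a $P$-module by
\begin{equation}\label{eq:action}
(L^k\Theta)_A=\Theta_{A^{(k)}}.
\end{equation}
For $b\in M$, along the path $A_ie^{2\pi\bi t\langle v_i,b\rangle}$ the potential is $W(s+2\pi\bi tb)$. Hence $L^b$ acts as the deck transformation $s\mapsto s-2\pi\bi b$.

\begin{lem}\label{lem:projective}
The $\Lambda$-module $\cH$ is finitely generated and projective of rank $\Vol(\Delta)$. For every sublattice $M'\subset M$,
$$\cH\otimes_\Lambda\bZ[M/M']=H_n(M_\bC/2\pi\bi M',\,M_\bC^-/2\pi\bi M';\bZ).$$
\end{lem}

\begin{proof}
View a $\Lambda$-module $B$ as a local system on $\bT$. Then $H_k(\bT,Z';B)$ vanishes for $k<n$ by (b). It vanishes for $k>n$ because $\bT$ and $Z'$ are smooth affine varieties, and so have the homotopy types of CW complexes of dimensions $n$ and $n-1$. Taking $B=\Lambda$, we see that the relative chain complex of the universal cover has homology only in degree $n$. This homology is $\cH$, which is finitely generated by (a). It follows that $H_{n+k}(\bT,Z';B)=\Tor_k^\Lambda(\cH,B)$. The higher Tor groups vanish for all $B$, so $\cH$ is projective, and $k=0$ gives the displayed formula. The rank is given by (c).
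\end{proof}

\subsection{Hankel cycles and the lattice isomorphism}

Let $\fh\subset\bC$ be the polygonal path with successive vertices
$$\log r-\pi\bi,\quad-\pi\bi,\quad\pi\bi,\quad\log r+\pi\bi.$$
On $\fh$ we have $1\leq|e^\zeta|\leq r$ and $\re e^\zeta\leq1$, and $e^\zeta=-r$ at both endpoints. The $\zeta_i$, $i\in\sigma$, are affine coordinates on $M_\bC$. We order them so that $\bigwedge_{i\in\sigma}d\zeta_i=|G_\sigma|\,ds$, and define the \emph{Hankel cycle}
$$\Theta_\sigma=\{s\in M_\bC\mid\zeta_i\in\fh\text{ for all }i\in\sigma\}\cong\fh^\sigma,$$
with the product orientation. Put $W_\sigma=\sum_{i\in\sigma}W_i$. By \eqref{eq:small},
\begin{equation}\label{eq:boundary}
\re W\leq\re W_\sigma+\sum_{j\notin\sigma}|W_j|\leq-r+(r-1)=-1\quad\text{on }\partial\Theta_\sigma.
\end{equation}
Since $\Theta_\sigma$ moves continuously with $A$, it defines an element of $\cH$. By \eqref{eq:action},
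\begin{equation}\label{eq:shift}
L^k\Theta_\sigma=\{s\mid\zeta_i\in\fh-2\pi\bi k_i\text{ for all }i\in\sigma\}.
\end{equation}
In particular, $P$ acts on $\Theta_\sigma$ through $P_\sigma$.

Let $\cH^*=\Hom_\Lambda(\cH,\Lambda)$, with the $P$-module structure $(F\xi)(\Theta)=\xi(F\Theta)$. Write $[\,\cdot\,]_0$ for the constant coefficient of a Laurent polynomial. For $\xi\in\cH^*$, define
$$\res_\sigma(\xi)=\sum_{k\in\bZ^\sigma}[\xi(L^k\Theta_\sigma)]_0\,L^{-k}\in P_\sigma.$$
The sum is finite because $M$ has finite index in $\bZ^\sigma$. The map $\res_\sigma$ is $P$-linear, and $\xi(F\Theta_\sigma)=\tr_\sigma(F\res_\sigma(\xi))$ for $F\in P_\sigma$. The next proposition is the source of integrality.

\begin{prop}\label{prop:glue}
For every $\xi\in\cH^*$, the tuple $\res(\xi)=(\res_\sigma(\xi))_\sigma$ belongs to $R$.
\end{prop}

\begin{proof}
Let $\tau=\sigma\cap\sigma'$, possibly empty. We must compare $\res_\sigma(\xi)|_\tau$ with $\res_{\sigma'}(\xi)|_\tau$. After multiplying $\xi$ by a monomial, it is enough to compare their constant coefficients. The first of these is
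\begin{equation}\label{eq:constant}
\sum_{k\in\bZ^{\sigma\setminus\tau}}[\xi(L^k\Theta_\sigma)]_0.
\end{equation}
The lattice $M_\tau=M\cap\tau^\perp$ has finite index in $\bZ^{\sigma\setminus\tau}$. The functional $\Theta\mapsto\sum_{b\in M_\tau}[\xi(L^b\Theta)]_0$ factors through $\cH_\tau=\cH\otimes_\Lambda\bZ[M/M_\tau]$, and \eqref{eq:constant} is its value on
$$\Theta_{\sigma,\tau}=\sum_{k\in\bZ^{\sigma\setminus\tau}/M_\tau}L^k\Theta_\sigma\in\cH_\tau.$$
So it suffices to prove that $\Theta_{\sigma,\tau}=\Theta_{\sigma',\tau}$. By Lemma~\ref{lem:projective} this can be checked in $M_\bC/2\pi\bi M_\tau$.

In the locally finite chain $\sum_{k\in\bZ}(\fh-2\pi\bi k)$ the horizontal segments cancel, leaving the imaginary axis. Hence $\Theta_{\sigma,\tau}$ is represented by the compact connected manifold with boundary
$$B_\sigma=\{s\mid\zeta_i\in\fh\text{ for }i\in\tau,\ \re\zeta_i=0\text{ for }i\in\sigma\setminus\tau\}/2\pi\bi M_\tau.$$
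For $s\in B_\sigma$ there is a unique $\eta(s)\in M_\tau\otimes\bR$ such that $s+\eta(s)\in B_{\sigma'}$. The map $s\mapsto s+\eta(s)$ is a homeomorphism $B_\sigma\to B_{\sigma'}$. It preserves orientation, because it preserves $\im s$, and $\im s$ is a positively oriented coordinate on the parts where the $\zeta_i$, $i\in\tau$, lie in the vertical segment of $\fh$.

Consider the homotopy $s+t\eta(s)$, $0\leq t\leq1$. It leaves $W_i$ unchanged for $i\in\tau$. For $j\notin\tau$, the function $|W_j|$ is monotone in $t$, and it is at most $1$ at both ends by \eqref{eq:small}. If $s\in\partial B_\sigma$, then $W_i=-r$ for some $i\in\tau$. So $\re W\leq-r+(r-1)<0$ throughout the homotopy of the boundary. Thus $B_\sigma$ and $B_{\sigma'}$ are homologous as relative cycles.
\end{proof}

Take a point of $\cU$ at which the $\log A_i$, $i\in I$, are real and $A_j=0$ for $j\in J$. There $W$ is positive on $M_\bR$, so we have a map of pairs
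$$\im:(M_\bC,M_\bC^-)\to(M_\bR,M_\bR\setminus\{0\}).$$
Let $\deg:\cH\to\bZ$ be the induced map on $H_n$. Up to a fixed sign, it is the intersection number with the real locus $M_\bR$. As relative cycles are compact, the formula
$$\xi_0(\Theta)=\sum_{b\in M}\deg(L^b\Theta)\,L^{-b}$$
defines an element $\xi_0\in\cH^*$.

\begin{thm}\label{thm:lattice}
There is a unique $P$-linear isomorphism $\mir_T:K^c_T\to\cH$ such that
\begin{equation}\label{eq:characterization}
\xi_0(F\mir_T(E))=\chi_T(E\otimes F)\quad\text{for all }E\in K^c_T,\ F\in P.
\end{equation}
It sends $\cO_{p_\sigma}$ to $\Theta_\sigma$.
\end{thm}

\begin{proof}
By \eqref{eq:shift}, $\deg(L^k\Theta_\sigma)$ is $1$ for $k=0$ and vanishes for all other $k\in\bZ^\sigma$. So $\res(\xi_0)=1$. By Propositions~\ref{prop:glue} and~\ref{prop:R}(1), the $P$-linear map $\res:\cH^*\to R$ is surjective. Both modules have rank $\Vol(\Delta)$ over $\Lambda$, and $\cH^*$ is torsion-free. Hence $\res$ is an isomorphism, and $\cH^*=P\xi_0$.

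Since $\cH$ is finitely generated and projective, dualizing gives
$$K^c_T\cong\Hom_\Lambda(R,\Lambda)\cong\Hom_\Lambda(\cH^*,\Lambda)=\cH.$$
This isomorphism satisfies \eqref{eq:characterization}, which determines it because $\cH^*=P\xi_0$. Finally, $\xi_0(F\Theta_\sigma)=\tr_\sigma(F|_\sigma)=\chi_T(\cO_{p_\sigma}\otimes F)$ by \eqref{eq:chi_point}.
\end{proof}

We now tensor with $\bZ$ over $\Lambda$. By Lemmas~\ref{lem:duality}, \ref{lem:projective} and~\ref{lem:LG}, we obtain an isomorphism
$$\mir:K^c=K^c_T\otimes_\Lambda\bZ\cong\cH\otimes_\Lambda\bZ=H_n(\bT,\bT^-;\bZ)\cong H_n(\check X_A;\bZ).$$
It is flat in $A$, since the maps of Lemma~\ref{lem:LG} are induced by inclusions defined over all of $\cU$. Its $P$-linearity is Theorem~\ref{thm:main}(3).

\subsection{Intersection numbers}

Let $\widehat\fh$ be the full Hankel contour, obtained by extending the horizontal segments of $\fh$ to $\re\zeta=+\infty$.

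\begin{lem}\label{lem:product}
The cycle $\widehat\Theta_\sigma$ can be deformed to $\widehat\fh^{\,\sigma}$ by moving its collar, in such a way that $\re W_\sigma\leq-e^t$ at collar parameter $t$ throughout the deformation.
\end{lem}

\begin{proof}
For $0\leq\theta\leq1$ define $\kappa_\theta:\fh\to[0,1]$ by $\kappa_\theta(\zeta)=\theta+(1-\theta)\re\zeta/\log r$. It equals $1$ at the endpoints. Attach to $\fh^\sigma$ the collar $(\zeta_i+t\kappa_\theta(\zeta_i))_{i\in\sigma}$, where $(\zeta_i)\in\partial(\fh^\sigma)$ and $t\geq0$. This gives $\widehat\Theta_\sigma$ for $\theta=1$ and $\widehat\fh^{\,\sigma}$ for $\theta=0$. On the collar, $\re W_\sigma\leq(n-1-r)e^t\leq-e^t$.
\end{proof}

\begin{prop}\label{prop:intersection}
For $E,E'\in K^c$ we have $\mir(E)\cdot\mir(E')=(-1)^{n(n+1)/2}\chi(E,E')$.
\end{prop}

\begin{proof}
Consider two locally finite $n$-cycles on whose supports $\re W$ is proper, and is bounded above on the first and below on the second. The supports meet in a compact set, so the intersection number is defined. It is invariant under homologies with the same support conditions.

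The involution $\iota(u,v,z)=(-u,-v,z)$ is isotopic to the identity and reverses the sign of $W$. So if $C,C'$ correspond to $\Theta,\Theta'$ in Lemma~\ref{lem:LG}, then
$$C\cdot C'=C\cdot\iota C'=\widehat\Theta\cdot\iota\widehat\Theta',$$
and the last number can be computed in $\bT$. On $M_\bC$, the involution lifts to translation by $-\pi\bi\mathbf e$. Thus $C\cdot C'$ is the value at $L=1$ of
$$\langle\Theta,\Theta'\rangle=\sum_{b\in M}\Big(\widehat\Theta\cdot\big(\widehat{L^b\Theta'}-\pi\bi\mathbf e\big)\Big)L^{-b}\in\Lambda,$$
where $\Theta$ and $\Theta'$ now denote lifts to $\cH$. The sum is finite because $\im s$ is bounded on each cycle. We claim that
\begin{equation}\label{eq:pairing}
\langle\mir_T(E),\mir_T(E')\rangle=(-1)^{n(n+1)/2}\chi_T(E^\vee\otimes E').
\end{equation}
Both sides are $\Lambda$-linear in $E'$, and are linear in $E$ up to the involution $L^b\mapsto L^{-b}$. By Proposition~\ref{prop:R}(3), it is enough to compare constant coefficients for $E=L^k\cO_{p_\sigma}$ and $E'=L^{k'}\cO_{p_{\sigma'}}$.

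Suppose that $\sigma\neq\sigma'$, so that the right side vanishes. Choose $i\in\sigma\setminus\sigma'$ and $j\in\sigma'\setminus\sigma$. By \eqref{eq:small}, we have $|W_i|>|W_j|$ on $\widehat\Theta_\sigma$ and $|W_i|<|W_j|$ on $\widehat\Theta_{\sigma'}$. These inequalities are preserved by imaginary translations. So the cycles are disjoint and the left side vanishes too.

Suppose that $\sigma=\sigma'$. After a translation we may take $k=0$. By Lemma~\ref{lem:product}, and the invariance above applied to $W_\sigma$, we may replace $\widehat\Theta_\sigma$ by $\widehat\fh^{\,\sigma}$. The intersection number is then
$$(-1)^{n(n-1)/2}\prod_{i\in\sigma}\widehat\fh\cdot(\widehat\fh-\pi\bi-2\pi\bi k_i').$$
Move the vertical side of the second contour to the left. It then meets $\widehat\fh$ only if $k'_i=0$ or $k'_i=-1$, in the single point $\zeta=0$, with sign $-1$ or $+1$ respectively. So the $i$-th factor is $-[(1-L_i)L_i^{k'_i}]_0$. On the other hand, the Koszul resolution gives $\cO_{p_\sigma}^\vee=\prod_{i\in\sigma}(1-L_i)$ in $K_T$. By \eqref{eq:chi_point}, the constant coefficient of $\chi_T(E^\vee\otimes E')$ is $\prod_{i\in\sigma}[(1-L_i)L_i^{k'_i}]_0$. This proves \eqref{eq:pairing}, and the proposition follows by setting $L=1$.
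\end{proof}

\section{Gamma series and period integrals}\label{sec:periods}

In this section we compute the periods of the cycles $\mir_T(E)$, for all values of the equivariant parameter. We then deduce Theorems~\ref{thm:main} and~\ref{thm:CLL}.

\subsection{Gamma series}\label{subsec:Gamma}

A vector $\lambda\in N_\bC$ defines a homomorphism
$$\Lambda\to\bC,\quad g\mapsto g(\lambda),\qquad L^b(\lambda)=e^{-2\pi\bi\langle\lambda,b\rangle}.$$
Let $K_\lambda=K_T\otimes_\Lambda\bC$ and $\chi_\lambda$ be the corresponding specializations. Thus $K_0=K\otimes\bC$ and $\chi_0=\chi$. By Proposition~\ref{prop:R}, $K_\lambda$ is a finite-dimensional quotient of $P\otimes\bC$. Its spectrum is the finite set $\cS_\lambda=\bigcup_\sigma\cS^\sigma_\lambda$, where
$$\cS^\sigma_\lambda=\{p\in(\bC^\times)^I\mid p_j=1\text{ for }j\notin\sigma,\ p^b=e^{-2\pi\bi\langle\lambda,b\rangle}\text{ for }b\in M\}.$$
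The set $\cS^\sigma_\lambda$ has $|G_\sigma|$ elements. By \eqref{eq:chi_point} and the orthogonality of characters,
\begin{equation}\label{eq:chi_lambda}
\chi_\lambda(\cO_{p_\sigma}\otimes F)=\frac1{|G_\sigma|}\sum_{p\in\cS^\sigma_\lambda}F(p).
\end{equation}

For $d\in\bC^I\times\bZ_{\geq0}^J$ put
$$\psi(d)=\prod_{i\in I}\frac{A_i^{d_i}}{\Gamma(1+d_i)}\prod_{j\in J}\frac{A_j^{d_j}}{d_j!},\qquad e^{2\pi\bi d}=(e^{2\pi\bi d_i})_{i\in I}.$$
Let $\bL_\lambda$ be the set of such $d$ with $\sum_{i\in I\cup J}d_iv_i=-\lambda$ and $e^{2\pi\bi d}\in\cS_\lambda$. It is the union of the sets
$$\bL^\sigma_\lambda=\{d\in\bL_\lambda\mid d_j\in\bZ\text{ for }j\notin\sigma\}=\{d\in\bL_\lambda\mid e^{2\pi\bi d}\in\cS^\sigma_\lambda\}.$$

Near a given $d\in\bL_\lambda$, the substitution $L_i=e^{2\pi\bi d_i}$ turns $\psi$ into a holomorphic germ at the point $p=e^{2\pi\bi d}$. Let $\Phi_{\lambda,d}\in K_\lambda$ be the element whose component in the local ring at $p$ is this germ, and whose other components vanish. The \emph{Gamma series} is
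$$\Phi_\lambda(A)=\sum_{d\in\bL_\lambda}\Phi_{\lambda,d},\qquad\Phi(A)=\Phi_0(A).$$
Its convergence is part of Theorem~\ref{thm:period}. If $X$ is a manifold, then $\cS_0=\{1\}$, $\bL_0=H_2(X;\bZ)$ and $\ch L_i=e^{D_i}$, so we recover \eqref{eq:Gamma_manifold}. For an orbifold, the points of $\cS_0$ correspond to the components of the inertia stack.

\subsection{Period integrals}

For $\Theta\in\cH$ define
$$\Pi_\lambda(\Theta)=\frac1{(2\pi\bi)^n}\int_{\widehat\Theta}e^{W+\langle\lambda,s\rangle}\,ds.$$
Since $e^W$ decays doubly exponentially along the collar, this is an entire function of $\lambda$ and depends only on the homology class. Because $L^b$ acts by a deck transformation, we have $\Pi_\lambda(g\Theta)=g(\lambda)\Pi_\lambda(\Theta)$ for $g\in\Lambda$.

\begin{lem}\label{lem:Hankel}
For $A\in\cU$ and $F\in P_\sigma$,
$$\Pi_\lambda(F\Theta_\sigma)=\frac1{|G_\sigma|}\sum_{d\in\bL^\sigma_\lambda}F(e^{2\pi\bi d})\,\psi(d).$$
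When the terms are indexed by $(d_j)_{j\notin\sigma}$, they have a summable majorant which is uniform for $\lambda$ in a compact set.
\end{lem}

\begin{proof}
We may take $F=L^k$. Expand $e^{W_j}$ as a power series for each $j\notin\sigma$. By \eqref{eq:boundary},
$$|e^{W_\sigma}|\exp\Big(\sum_{j\notin\sigma}|W_j|\Big)\leq\exp(-e^t)$$
on the collar, while $|e^{\langle\lambda,s\rangle}|$ grows at most exponentially in $t$. This justifies termwise integration and gives the majorant.

Given integers $d_j\geq0$ for $j\notin\sigma$, define $d_i$ for $i\in\sigma$ by $\sum d_iv_i=-\lambda$. The corresponding term of $e^{W+\langle\lambda,s\rangle}ds$ is
$$\frac1{|G_\sigma|}\prod_{j\notin\sigma}\frac{A_j^{d_j}}{d_j!}\ \bigwedge_{i\in\sigma}A_i^{d_i}\exp(e^{\zeta_i}-d_i\zeta_i)\,d\zeta_i.$$
By Lemma~\ref{lem:product} and Stokes' theorem, we can integrate it over a product of translates of $\widehat\fh$. Hankel's formula gives
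$$\frac1{2\pi\bi}\int_{\widehat\fh-2\pi\bi k_i}\exp(e^\zeta-d_i\zeta)\,d\zeta=\frac{e^{2\pi\bi k_id_i}}{\Gamma(1+d_i)}.$$
The remaining elements of $\bL^\sigma_\lambda$ have a negative integer $d_j$ for some $j\in I\setminus\sigma$, and $\psi$ vanishes on them.
\end{proof}

\begin{thm}\label{thm:period}
For all $A\in\cU$ and $\lambda\in N_\bC$, the series $\Phi_\lambda(A)$ converges absolutely, and
$$\Pi_\lambda(\mir_T(E))=\chi_\lambda(E\otimes\Phi_\lambda(A))\quad\text{for all }E\in K^c_T.$$
\end{thm}

\begin{proof}
Write $gE=\sum_\sigma F_\sigma\cO_{p_\sigma}$ as in Proposition~\ref{prop:R}(3). The difficulty is that $g(\lambda)$ may vanish, so we approach $\lambda$ along a line. Choose $\mu\in N_\bC$ such that $g(t):=g(\lambda+t\mu)$ is nonzero for $0<|t|\leq1$. Let $\mu^\sigma$ be the vector supported on $\sigma$ with $\sum\mu_i^\sigma v_i=\mu$. Then $d\mapsto d-t\mu^\sigma$ is a bijection $\bL^\sigma_\lambda\to\bL^\sigma_{\lambda+t\mu}$, and multiplication by $e^{-2\pi\bi t\mu^\sigma}$ is a bijection $\cS^\sigma_\lambda\to\cS^\sigma_{\lambda+t\mu}$.

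For $d\in\bL_\lambda$ and $0<|t|\leq1$, put
$$Z_d(t)=\frac1{g(t)}\sum_{\sigma:\,d\in\bL^\sigma_\lambda}\frac1{|G_\sigma|}F_\sigma\big(e^{2\pi\bi(d-t\mu^\sigma)}\big)\,\psi(d-t\mu^\sigma).$$
By Theorem~\ref{thm:lattice} and Lemma~\ref{lem:Hankel},
\begin{equation}\label{eq:circle}
\Pi_{\lambda+t\mu}(\mir_T(E))=\sum_{d\in\bL_\lambda}Z_d(t),\qquad\sum_{d\in\bL_\lambda}\max_{|t|=1}|Z_d(t)|<\infty.
\end{equation}

We claim that $Z_d$ extends holomorphically to $t=0$, with value $\chi_\lambda(E\otimes\Phi_{\lambda,d})$. Choose $F\in P\otimes\bC$ which agrees to high order with the germ of $\psi$ at $e^{2\pi\bi d}$, and which vanishes to high order at the other points of $\cS_\lambda$. We take the order so large that $F$ represents $\Phi_{\lambda,d}$, and larger than the order of vanishing of $g(t)$ at $t=0$. By \eqref{eq:chi_lambda},
$$\chi_{\lambda+t\mu}(E\otimes F)=\frac1{g(t)}\sum_\sigma\frac1{|G_\sigma|}\sum_{p\in\cS^\sigma_\lambda}(F_\sigma F)\big(p\,e^{-2\pi\bi t\mu^\sigma}\big).$$
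By the choice of $F$, the right side is $Z_d(t)+O(t)$ as $t\to0$. The left side is entire in $t$, because $\chi_T(E\otimes F)$ is a Laurent polynomial, and its value at $t=0$ is $\chi_\lambda(E\otimes\Phi_{\lambda,d})$. This proves the claim.

Now average \eqref{eq:circle} over the circle $|t|=1$. We get
$$\Pi_\lambda(\mir_T(E))=\sum_{d\in\bL_\lambda}\chi_\lambda(E\otimes\Phi_{\lambda,d}),$$
with absolute convergence. As this holds for all $E$ and the pairing is perfect, $\Phi_\lambda(A)$ converges absolutely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The isomorphism and part (3) were obtained after Theorem~\ref{thm:lattice}. Part (2) is Proposition~\ref{prop:intersection}. Part (1) follows from Lemma~\ref{lem:LG} and Theorem~\ref{thm:period} with $\lambda=0$.

Let $X$ be a manifold. For the uniqueness statement we show that
\begin{equation}\label{eq:injective}
\text{a flat class in $H_n(\check X_A;\bC)$ whose period vanishes on $\cU$ is zero.}
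\end{equation}
Write the class as $\mir(E)$ with $E\in K^c\otimes\bC$. By (1) and (3), $\chi(E\otimes F\otimes\Phi(A))=0$ for all $F\in K$. Every nonzero $d\in H_2(X;\bZ)$ has a negative entry $d_i$, since $\sum d_i=0$. So \eqref{eq:Gamma_manifold} shows that $\Phi(A)$ has rank $1$, and it is therefore a unit of the local ring $K\otimes\bC$. Lemma~\ref{lem:duality} now gives $E=0$.
\end{proof}

\subsection{The SYZ map}

Let $X$ be a manifold. For $j\in I$ put
$$\Xi_j(y)=\sum_{\substack{d\in H_2(X;\bZ):\ d_j<0,\\ d_i\geq0\text{ for }i\neq j}}\frac{(-1)^{d_j}(-d_j-1)!}{\prod_{i\neq j}d_i!}\,y^d,\qquad y^d=\prod_iA_i^{d_i}.$$
The \emph{toric mirror map} $y\mapsto q(y)$ is defined by
$$\log q_a(y)=\log y_a-\sum_jQ^a_j\,\Xi_j(y).$$
It is a local isomorphism near the origin. The only input we need from open Gromov-Witten theory is the following.

\begin{thm}[Theorems 1.4 and 1.5 in \cite{CCLT16}]\label{thm:CCLT}
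For a semi-projective toric Calabi-Yau manifold, $1+\delta_i(q(y))=\exp\Xi_i(y)$ for all $i\in I$. Hence the SYZ map $\phi$ is the inverse of the toric mirror map.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:CLL}]
Extend $\rk$ and $c_1$ linearly to $K\otimes\bC$. For a negative integer $k$ we have
$$\frac1{\Gamma(1+k+x)}=(-1)^{k-1}(-k-1)!\,x+O(x^2).$$
So in degree two, only $d=0$ and the $d$ with exactly one negative entry contribute to \eqref{eq:Gamma_manifold}. Using $\sum_iD_i=0$, we find
\begin{equation}\label{eq:c1}
\rk\Phi(A)=1,\qquad2\pi\bi\,c_1(\Phi(A))=\sum_{i\in I}\big(\log A_i-\Xi_i(y)\big)D_i.
\end{equation}

Since $K^c=\Hom(K,\bZ)$, there are classes $E_0,E_1,\ldots,E_l\in K^c$ with
$$\chi(E_0\otimes F)=\rk F,\qquad\chi(E_a\otimes F)=c_1(F)\cdot\gamma_a\qquad(F\in K).$$
The map $(\rk,c_1):K\to\bZ\oplus H^2(X;\bZ)$ is surjective. Its transpose is therefore a split injection, and $E_0,\ldots,E_l$ extend to a basis of $K^c$. Put $\Gamma_0=\mir(E_0)$ and $\Gamma_a=-\mir(E_a)$. These extend to a basis of $H_n(\check X_A;\bZ)$. By Theorem~\ref{thm:main}(1) and \eqref{eq:c1},
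$$\int_{\Gamma_0}\check\Omega=2\pi\bi,\qquad\int_{\Gamma_a}\check\Omega=-\log q_a(y).$$
By Theorem~\ref{thm:CCLT}, $q(y)=q$ when $y=\phi(q)$.

Finally, let $\Gamma'$ be a flat complex class satisfying the $a$-th equation of \eqref{eq:CLL}. The period of $\check\Omega$ on $\Gamma'-\Gamma_a$ is a constant in $2\pi\bi\bZ$. So $\Gamma'\in\Gamma_a+\bZ\Gamma_0$ by \eqref{eq:injective}.
\end{proof}

\begin{nb}\label{nb:normalization}
Suppose that $l\geq1$, and that Conjecture~\ref{conj:CLL} holds for a constant multiple $\varrho\check\Omega$ with classes $\Gamma'_a$. Then $\varrho\Gamma'_1\in\Gamma_1+\bZ\Gamma_0$. Both $\Gamma_1'$ and the elements of $\Gamma_1+\bZ\Gamma_0$ are primitive, so $\varrho=\pm1$. In particular, the conjecture fails for the unnormalized form $\Omega$.
\end{nb}

\section{Discussions}\label{sec:discussions}

\subsection{Periods and closed Gromov-Witten invariants}

Let $X$ be a manifold, and let $I_X$ and $J_X$ be its small $I$- and $J$-functions. Comparing \eqref{eq:Gamma_manifold} with the definition of $I_X$ gives
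$$\ch\Phi(A)=I_X(y,2\pi\bi)\prod_i\Gamma(1+D_i/2\pi\bi)^{-1}.$$
The reflection formula and $c_1(X)=0$ give
$$\Td(X)=\prod_i\Gamma(1+D_i/2\pi\bi)\,\Gamma(1-D_i/2\pi\bi).$$
The non-equivariant limit of the toric mirror theorem \cite{G98,CCIT15} states that $I_X(y,z)=J_X(q(y),z)$. Theorems~\ref{thm:main} and~\ref{thm:CCLT} therefore give an enumerative meaning to every integral period of the SYZ mirror.

\begin{cor}
For $q$ near $0$, every class in $H_n(\check X_{\phi(q)};\bZ)$ is $\mir(E)$ for a unique $E\in K^c(X)$, and
$$\int_{\mir(E)}\Omega=(2\pi\bi)^n\int_X\ch(E)\,J_X(q,2\pi\bi)\prod_{i\in I}\Gamma\Big(1-\frac{D_i}{2\pi\bi}\Big).$$
\end{cor}

This is the mirror symmetric Gamma conjecture (see \cite{I23}) for $X$, with the mirror written in terms of open invariants. It is proposed in \cite[Remark 4]{CLT13} that all these periods can also be expressed through bulk-deformed open invariants. We do not address that proposal.

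\subsection{Noncompact cycles and Lagrangians}

The proof of Theorem~\ref{thm:lattice} also describes the dual lattice. It gives an isomorphism $K(X)\cong H^n(\bT,\bT^-;\bZ)$, under which $\cO_X$ corresponds to the positive real locus and the other line bundles to its monodromy translates. In particular these translates generate the group. This is a lattice of rank $\Vol(\Delta)$ for the noncompact branes considered in \cite{Han24}.

Our results concern homology classes. Formula \eqref{eq:characterization} and Theorem~\ref{thm:main}(2) are the numerical identities that homological mirror symmetry predicts, but we have not constructed Lagrangian representatives of the classes $\mir(E)$. Such Lagrangians are studied by Gross and Matessi \cite{GMa15} in dimension 3, and by Fang, Sun and Zhou \cite{FSZ26} in a microlocal setting for canonical bundles of toric Fano orbifolds. We expect their classes to agree with ours, and \eqref{eq:characterization} reduces this to a computation of intersection numbers with translates of the real locus.

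\end{document}
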